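\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{nonexample}[theorem]{Non-example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Zh}{\mathbb{Z}[1/2]}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\KP}{\mathit{KP}}
\newcommand{\GW}{\mathit{GW}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Proj}{Proj}
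\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{The stable homology of definite orthogonal and unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Algebraic $K$-theory describes the stable homology of general linear groups,
  and hermitian $K$-theory describes that of split orthogonal and unitary
  groups.  For the compact groups $O(n)$ and $U(n)$, made discrete, such a
  description has been available only in low degrees.  We give one in all
  degrees.  We show that the $K$-theory of positive definite forms is the fiber
  of a signature map from hermitian to topological $K$-theory, and that away
  from $2$ it is the part of algebraic $K$-theory fixed by duality.  This
  applies to every unital $C^*$-algebra and to every formally real field; for a
  field, the relevant $K$-theory is that of its real holomorphy ring.  As a
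  consequence, the groups $O_n(F)$ can fail to be homologically stable even with
  rational coefficients.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{sah}, Sah studied the homology of the compact classical groups $O(n)$,
$U(n)$ and $Sp(n)$, regarded as discrete groups.  He showed that $H_d$ is
independent of $n$ once $n>d$, which raises the problem of identifying the
stable groups.  In degrees at most $3$ they were related to $K_2(\C)$ and
$K_3(\C)$ by Sah, by Dupont--Parry--Sah \cite{dps}, and by
B\"okstedt--Brun--Dupont \cite{bbd}, who proved that $O(n)\to O^1(1,n)$ is a
homology isomorphism in degrees less than $n$.  These results are central to
spherical scissors congruence; see \cite{dupont}.  We know of no identification
of the stable groups in higher degrees.  Hermitian $K$-theory
\cite{karoubi-quillen} does not apply directly, because it stabilizes by
hyperbolic planes and a definite form contains none.

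The same problem can be posed over any formally real field $F$, for the groups
$O_n(F)$ preserving a sum of $n$ squares.  Vogtmann \cite{vogtmann} proved that
these are homologically stable when $F$ has finite Pythagoras number, and
Collinet \cite{collinet} treated $S$-arithmetic rings.  For number fields the
rational homology is known through the work of Borel and Yang \cite{borelyang}.
One can also pose the problem for the unitary groups of a $C^*$-algebra, where
the first homology is studied using the determinant of de la Harpe and Skandalis
\cite{dlhs}.

In this paper we solve all of these cases at once, by expressing the stable
homology in terms of hermitian and algebraic $K$-theory.  We work with a
\emph{dense pair}: a ring with involution $A$, together with a map to a
$C^*$-algebra $B$ which has dense image and detects invertible matrices (see
Definition~\ref{def:pair}).  Write $\KP(A)$ for the direct sum $K$-theory of
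those hermitian forms over $A$ that are positive definite over $B$, and $\GW(A)$
for that of all nondegenerate hermitian forms.

\begin{maintheorem}[See Theorem~\ref{thm:cofiber}]
  For every dense pair $A\to B$ there is a cofiber sequence of connective
  spectra
  \[\KP(A)\longrightarrow \GW(A)\xrightarrow{\ s_-\ }\Kt(B),\]
  where $s_-$ takes a form to its negative definite part.
\end{maintheorem}

Away from $2$ the hermitian $K$-theory can be eliminated.  Let $\tau$ be the
involution on algebraic $K$-theory induced by $g\mapsto (g^*)^{-1}$.

\begin{maintheorem}[See Corollary~\ref{cor:cstar}]
  Let $A$ be a unital real or complex $C^*$-algebra, and regard
  $U_\infty(A)$ as a discrete group.  Then
  $\KP_n(A)[1/2]\cong K_n(A)[1/2]^\tau$ for all $n\ge0$.  The map
  $U_\infty(A)\to \GL_\infty(A)$ is split injective on homology with $\Zh$
  coefficients, and
  \[H_*(U_\infty(A);\Q)\cong \Sym\Big(\bigoplus_{n\ge1}K_n(A)_\Q^\tau\Big).\]
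\end{maintheorem}

Taking $A=\R$, $\C$ or $\mathbb H$ gives the homology of the compact classical
groups throughout Sah's stable range.  For a general formally real field the
answer is not the $K$-theory of the field, but that of a subring.

\begin{maintheorem}[See Theorem~\ref{thm:field}]
  Let $F$ be a formally real field and let $\mathcal H\subseteq F$ be its real
  holomorphy ring.  The map $O_\infty(F)\to \GL_\infty(\mathcal H)$ is split
  injective on homology with $\Zh$ coefficients, and
  \[H_*(O_\infty(F);\Q)\cong
    \Sym\Big(\bigoplus_{n\ge1}K_n(\mathcal H)_\Q^\tau\Big).\]
\end{maintheorem}

When the Pythagoras number is infinite, the spinor norm prevents $H_1(O_n(F))$
from stabilizing.  That obstruction is $2$-torsion, so one might hope to drop
the hypothesis in Vogtmann's theorem after inverting $2$.  This is not possible:

\begin{maintheorem}[See Corollary~\ref{cor:unstable}]
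  Let $F=\R(x_1,x_2,\ldots)$.  For infinitely many $n$ the map
  $H_2(O_n(F);\Q)\to H_2(O_{n+1}(F);\Q)$ is not surjective.
\end{maintheorem}

The main step is to show that the category of forms with $q$ negative directions
and their isometric embeddings has the homotopy type of the \emph{topological}
classifying space $B\GL_q(B)$.  The case $A=\R$ and $q=1$ is a stable form of
the theorem of B\"okstedt--Brun--Dupont, and like them we subdivide until all
simplices are small.  We then push each vertex into a new positive direction.
After this, the existence of a cone point is an open condition on Gram matrices,
and it can be checked on a single model.

\subsection*{Organization}
In Section~\ref{sec:forms} we introduce dense pairs and positive forms.  In
Section~\ref{sec:embeddings} we analyze the category of isometric embeddings and
prove Theorem~A.  In Section~\ref{sec:two} we invert $2$ and compare with
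algebraic $K$-theory.  Section~\ref{sec:applications} contains the applications.

\subsection*{Notation and conventions}
Rings are unital $\Q$-algebras with an anti-involution $*$, and modules are
finitely generated projective right modules.  All $C^*$-algebras are unital and
real; a complex one is regarded as real.  For a matrix $p$ over a $C^*$-algebra,
$p>0$ means that $p$ is positive and invertible.

All $K$-theory spectra are connective.  Group homology is always that of the
underlying discrete group.  We write $U_n(A)$ for the group of unitary
$n\times n$ matrices over $A$, and $\Sym$ for the free graded-commutative
algebra.

\section{Positive forms over dense pairs}\label{sec:forms}

\subsection{Basic definitions}

A \emph{form} over a ring $A$ is a module $V$ with a unimodular hermitian
pairing $\ip{-,-}$.  We write $-V$ for $V$ with the pairing negated, and
$\ip{G}$ for the free module with invertible Gram matrix $G$.  For tuples
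$f,g\in V^q$ we regard $\ip{f,g}$ as a $q\times q$ matrix.  The spectrum
$\GW(A)$ is the group completion of the groupoid of forms under orthogonal sum.
A form over a $C^*$-algebra is \emph{positive} if $\ip{v,v}\ge0$ for all $v$.

\begin{definition}\label{def:pair}
  A \emph{dense pair} is a $*$-homomorphism $\rho:A\to B$ from a ring to a
  $C^*$-algebra such that the following conditions hold:
  \begin{itemize}
  \item[(D1)] The image of $\rho$ is dense.
  \item[(D2)] A square matrix over $A$ is invertible if its image over $B$ is.
  \end{itemize}
  A form $V$ over $A$ is \emph{positive} if $V_B=V\otimes_AB$ is positive.  The
  spectrum $\KP(A)$ is the group completion of the groupoid of positive forms.
\end{definition}

We do not assume that $\rho$ is injective.  Conditions (D1) and (D2) imply that
a map $\phi$ of $A$-modules is an isomorphism if it becomes one over $B$.
Indeed, choose $\psi$ over $A$ close to the inverse, extend $\phi\psi$ and
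$\psi\phi$ by the identity to endomorphisms of free modules, and apply (D2).  In
particular, unimodularity can be checked over $B$.

\subsection{Forms over a $C^*$-algebra}

Let $B$ be a $C^*$-algebra, and let $B_k=C(\Delta^k,B)$; these form a simplicial
$C^*$-algebra $B_\bullet$.  A \emph{maximal negative submodule} of a form is an
orthogonal summand $N$ such that $-N$ and $N^\perp$ are positive forms.  We use
the following standard consequences of functional calculus; see for example
\cite{karoubi-quillen}.
\begin{itemize}
\item[(C1)] Every $B$-module carries a positive form, unique up to isometry.
  The restriction of a positive form to a direct summand is a positive form.
\item[(C2)] Every form is $V_+\perp V_-$ with $V_+$ and $-V_-$ positive.  Its
  maximal negative submodules are exactly the graphs of the operators
  $V_-\to V_+$ of norm less than $1$.
\item[(C3)] Every $B_k$-module is extended from $B$.  If $\Proj(B_k)$ denotes
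  the groupoid of $B_k$-modules, then $|\Proj(B_\bullet)|$ is the disjoint union
  of the classifying spaces of the topological groups $\GL(Q)$, over the
  isomorphism classes of $B$-modules $Q$.  Its group completion is $\Kt(B)$.
\item[(C4)] The functor $(P,Q)\mapsto P\perp -Q$ on pairs of positive forms
  induces an equivalence $\Kt(B)\oplus\Kt(B)\simeq|\GW(B_\bullet)|$.
\end{itemize}

\begin{definition}
  Fix $q\ge0$.  A \emph{frame} in a form $V$ over $B$ is a tuple $f\in V^q$
  which is a basis of a maximal negative submodule.  Equivalently,
  $\ip{f,f}<0$ and $f^\perp$ is positive.  Write $\Fr(V)\subseteq V^q$ for the
  space of frames.  For a form $V$ over $A$ we set $\Fr(V)=\Fr(V_B)$, and we
  call a tuple in $V^q$ a frame if its image is one.
\end{definition}

\begin{lemma}\label{lem:frames}
  Let $V$ be a form over $B$.
  \begin{enumerate}
  \item $\Fr(V)$ is a union of path components of the open set
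    $\{f\in V^q \mid \ip{f,f}<0\}$.  In particular, it is open.
  \item Let $j:V\to V'$ be an isometric embedding and let $f\in\Fr(V)$.  Then
    $j(f)$ is a frame if and only if $j(V)^\perp$ is positive.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Write $f=(f_+,f_-)$ with $f_\pm:B^q\to V_\pm$, so that
  $\ip{f,f}=f_+^*f_+-f_-^*f_-$.  If $\ip{f,f}<0$ then $f_-^*f_-$ is invertible,
  and the projection $f_-(f_-^*f_-)^{-1}f_-^*$ depends continuously on $f$.  By
  (C2), such an $f$ is a frame exactly when $f_-$ is an isomorphism, that is,
  when this projection is the identity.  The identity is isolated among
  projections, which proves (1).  Part (2) follows from
  $j(f)^\perp=j(f^\perp)\perp j(V)^\perp$.
\end{proof}

\subsection{Pairs with roots}

To relate $\KP(A)$ to the groups $U_n(A)$ we need a weak form of the existence
of square roots.  Write $A[i]=A\otimes\Q(i)$, with $i^*=-i$.  If $A\to B$ is a
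dense pair then so is $A[i]\to B[i]$, since $x+iy$ is invertible exactly when
$\left(\begin{smallmatrix}x&-y\\y&x\end{smallmatrix}\right)$ is.

\begin{definition}\label{def:roots}
  Consider the following condition on a dense pair:
  \begin{itemize}
  \item[(D3)] For every hermitian matrix $p$ over $A$ with $\rho(p)>0$ there are
    $r\ge0$ and an invertible matrix $f$ over $A$ such that
    $f^*f=p^{\oplus 2^r}$ and $[\rho(f)]=0$ in $\Kt_1(B)$.
  \end{itemize}
  The pair \emph{has roots} if both $A\to B$ and $A[i]\to B[i]$ satisfy (D3).
\end{definition}

\begin{example}\label{ex:cstar}
  For every $C^*$-algebra $B$ the identity $B\to B$ is a dense pair with roots:
  take $f=p^{1/2}$.
\end{example}

\begin{lemma}\label{lem:cofinal}
  If a dense pair satisfies (D3), then
  $H_*(\Omega^\infty_0\KP(A))\cong H_*(U_\infty(A))$.  In particular,
  $\KP_1(A)$ is the abelianization of $U_\infty(A)$.
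\end{lemma}

\begin{proof}
  Every $A$-module is a summand of some $A^n$, and so by (C1) it carries a
  positive form.  Thus every positive form is an orthogonal summand of $\ip{p}$
  for a matrix $p$ with $\rho(p)>0$, and by (D3) it is an orthogonal summand of
  some $\ip{1}^{\perp n}$.  The claim follows from the group completion theorem
  \cite{mcduffsegal}.
\end{proof}

\section{The category of isometric embeddings}\label{sec:embeddings}

Throughout this section $A\to B$ is a dense pair.  We do not use (D3).

\subsection{A model for the cofiber}

\begin{definition}
  Let $\E$ be the category with
  \begin{description}
  \item[objects] forms over $A$, and
  \item[morphisms] isometric embeddings with positive orthogonal complement.
  \end{description}
  It is symmetric monoidal under $\perp$.  Write $K(\E)$ for the group
  completion of $|\E|$.
\end{definition}

This is Quillen's category $\ip{S,X}$ \cite{grayson} for the action of positive
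forms on all forms.  The following lemma is standard, and we include the short
proof.

\begin{lemma}\label{lem:cone}
  There is a cofiber sequence $\KP(A)\to\GW(A)\to K(\E)$.
\end{lemma}

\begin{proof}
  The space $|\E|$ is the realization of the simplicial symmetric monoidal
  groupoid whose objects in degree $k$ are chains $V_0\to\cdots\to V_k$ in $\E$.
  Such a chain is determined up to unique isomorphism by $V_0$ and the $k$
  successive orthogonal complements.  Group completion commutes with
  realization, so $K(\E)$ is the realization of the bar construction
  $[k]\mapsto \GW(A)\oplus \KP(A)^{\oplus k}$.  This is the cofiber of
  $\KP(A)\to\GW(A)$.
\end{proof}

We now construct the signature map.  Let $\E_k$ be the category of pairs
$(V,N)$, where $V\in\E$ and $N$ is a maximal negative submodule of
$V\otimes_AB_k$.  A morphism is a morphism of $\E$ carrying $N$ onto $N'$.  By
(C2), for fixed $V$ the choices of $N$ form the singular complex of an open
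ball.  Thus $|\E_\bullet|$ is a homotopy colimit over $\E$ of contractible
spaces, and $|\E_\bullet|\to|\E|$ is an equivalence.  The symmetric monoidal
functors $(V,N)\mapsto N$ therefore give a map of $E_\infty$-spaces
\[\nu:|\E|\simeq|\E_\bullet|\longrightarrow|\Proj(B_\bullet)|.\]

\begin{definition}
  The \emph{negative signature} $s_-:\GW(A)\to K(\E)\to\Kt(B)$ is the map
  induced by $\nu$.  The \emph{positive signature} is $s_+=s_-\circ\iota$, where
  $\iota$ is the involution $V\mapsto -V$.  Both are natural in the dense pair.
\end{definition}

By Lemma~\ref{lem:frames}(2), $\Fr$ is a functor on $\E$.

\begin{lemma}\label{lem:fiber}
  The homotopy fiber of $\nu$ over $B^q$ is $\hocolim_\E\Fr$.
\end{lemma}

\begin{proof}
  By (C3), the preimage of the component of $B^q$ consists of the pairs $(V,N)$
  with $N\cong B_k^q$.  The singular $k$-simplices of $\Fr(V)$ are exactly the
  bases of such submodules $N$.  The group $\GL_q(B_k)$ acts freely on them, and
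  the quotient is the set of such $N$.  Thus, over this component, $\nu$ is the
  projection $(\hocolim_\E\Fr)_{h\GL_q(B_\bullet)}\to B\GL_q(B_\bullet)$.
\end{proof}

\subsection{A discrete model for the fiber}

For a form $V$ over $A$, let $\Sigma(V)$ be the simplicial complex whose
simplices are the nonempty finite sets $S\subseteq V^q$ such that the convex
hull of the image of $S$ in $V_B^q$ lies in $\Fr(V)$.

\begin{lemma}\label{lem:discrete}
  The map $\Sigma(V)\to\Fr(V)$ that is affine on each simplex is a weak
  equivalence, natural in $V\in\E$.
\end{lemma}

\begin{proof}
  Naturality is clear.  The nonempty convex open subsets $O\subseteq\Fr(V)$ form
  a cover which is closed under nonempty finite intersections, so
  $\hocolim_O O\simeq\Fr(V)$ \cite{duggerisaksen}.  Let $\Delta_O$ be the full
  simplex on the tuples in $V^q$ whose image lies in $O$.  It is nonempty by
  (D1), and hence contractible.  A compact convex subset of $\Fr(V)$ has a
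  convex open neighborhood in $\Fr(V)$, so the $\Delta_O$ cover $\Sigma(V)$.
  Since $\Delta_O\cap\Delta_{O'}=\Delta_{O\cap O'}$, we also have
  $\hocolim_O\Delta_O\simeq\Sigma(V)$.  The map of the lemma restricts to maps
  $\Delta_O\to O$ between contractible spaces, and the claim follows.
\end{proof}

\begin{definition}
  Let $\D$ be the category with
  \begin{description}
  \item[objects] pairs $(V,S)$, with $V\in\E$ and $S$ a simplex of $\Sigma(V)$,
    and
  \item[morphisms] $(V,S)\to(V',S')$ the morphisms $j:V\to V'$ of $\E$ with
    $j(S)\subseteq S'$.
  \end{description}
\end{definition}

By Lemma~\ref{lem:discrete} and Thomason's homotopy colimit theorem
\cite{thomason}, $|\D|\simeq\hocolim_\E\Fr$.

\subsection{Contractibility}

The next lemma supplies the cone point.  Given a nonempty finite set $\sigma$, a
$q\times q$ matrix $p>0$ over $B$ and a number $\epsilon>0$, define a block
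matrix $G(p)$ indexed by $\sigma\sqcup\{*\}$ by
\[G(p)_{vw}=-p+\epsilon\,\delta_{vw},\qquad G(p)_{v*}=G(p)_{*v}=-1,\qquad
  G(p)_{**}=-\epsilon\qquad(v,w\in\sigma).\]

\begin{lemma}\label{lem:model}
  Let $C$ be a compact set of $q\times q$ matrices $p>0$ over $B$, and suppose
  that $p-\epsilon>0$ and $p^{-1}-\epsilon>0$ for all $p\in C$.  For every $n$
  there is a $\delta>0$ with the following property.  Suppose that
  $|\sigma|\le n+1$, that $p\in C$, and that $G$ is a hermitian matrix whose
  blocks are within $\delta$ of those of $G(p)$.  Then for each $v\in\sigma$ we
  have $G_{vv}<0$, and the Schur complement of $G_{vv}$ in $G$ is positive and
  invertible.
\end{lemma}

\begin{proof}
  The conclusion is an open condition on $G$, so by compactness it suffices to
  prove it for $G=G(p)$.  Consider the form
  \[T=\ip{-p}\perp\ip{\epsilon 1_q}^{\perp\sigma}\perp\ip{p^{-1}-\epsilon}\]
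  over $B$.  Let $x$, $e_v$ (for $v\in\sigma$) and $y$ be the standard bases of
  its summands, and put
  \[g_v=x+e_v,\qquad g_*=xp^{-1}+y.\]
  These tuples have Gram matrix $G(p)$.  They form a basis of a direct summand
  $T'$ of $T$, with complement spanned by $x$.

  The tuple $x$ is a frame, and for $0\le t\le1$ the Gram matrix of $x+te_v$ is
  $-p+t^2\epsilon<0$.  By Lemma~\ref{lem:frames}(1), $g_v$ is a frame, so
  $g_v^\perp$ is positive.  The module $T'\cap g_v^\perp$ is a direct summand of
  $g_v^\perp$, and is therefore a positive form by (C1).  Its Gram matrix is the
  Schur complement in question.
\end{proof}

\begin{proposition}\label{prop:contractible}
  The category $\D$ is weakly contractible.
\end{proposition}

\begin{proof}
  It is nonempty, since it contains $\ip{-1_q}$ with its standard basis.  By
  simplicial approximation it suffices to show that every functor
  \[\Phi:\sigma\longmapsto(V_\sigma,S_\sigma)\]
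  from the face poset of a finite simplicial complex $L$ to $\D$ is
  null-homotopic.  For $\sigma'\subseteq\sigma$ we use $\Phi$ to regard
  $V_{\sigma'}$ as a submodule of $V_\sigma$.  Choose $f_v\in S_v$ for each
  vertex $v$.  Replacing $\Phi$ by a subfunctor, we may assume that
  $S_\sigma=\{f_v\mid v\in\sigma\}$.

  Let $C$ be the set of all matrices $-\ip{f,f}$ with $f$ in the convex hull of
  the image of some $S_\sigma$.  This is a compact set of positive invertible
  matrices.  Choose a rational $\epsilon>0$ satisfying the hypothesis of
  Lemma~\ref{lem:model}, and let $\delta$ be given by that lemma for $n=\dim L$.

  \emph{Step 1: subdividing.}  Let $f_\sigma$ be the average of the $f_v$ for
  $v\in\sigma$; this is defined over $A$ because $A$ is a $\Q$-algebra.  On the
  face poset of the barycentric subdivision of $L$ define
  \[\Phi'(\sigma_0\subset\cdots\subset\sigma_r)
    =(V_{\sigma_r},\{f_{\sigma_0},\ldots,f_{\sigma_r}\}).\]
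  Both $\Phi'$ and the composite of $\Phi$ with the homotopy equivalence
  $(\sigma_0\subset\cdots\subset\sigma_r)\mapsto\sigma_r$ map naturally to the
  functor with values
  $(V_{\sigma_r},S_{\sigma_r}\cup\{f_{\sigma_0},\ldots,f_{\sigma_r}\})$.  So we
  may replace $\Phi$ by $\Phi'$.  This preserves $\dim L$, and the new convex
  hulls lie in the old ones.  Repeating this often enough, we may assume by
  uniform continuity that for every simplex $\sigma$ there is a $p\in C$ with
  \begin{equation}\label{eq:small}
    \|\rho\ip{f_v,f_w}+p\|<\delta\qquad\text{for all }v,w\in\sigma.
  \end{equation}

  \emph{Step 2: adding positive directions.}  Let
  $W_\sigma=V_\sigma\perp\ip{\epsilon1_q}^{\perp\sigma}$.  Write $e_v$ for the
  standard basis of the summand indexed by $v$, and set $g_v=f_v+e_v$.  A convex
  combination of the $f_v$ and the $g_v$ has the form $f+\sum t_ve_v$, where
  $-\ip{f,f}\in C$, $t_v\ge0$ and $\sum t_v\le1$.  Its Gram matrix is at most
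  $\ip{f,f}+\epsilon<0$, so it is a frame by Lemma~\ref{lem:frames}(1).  We
  obtain morphisms of $\D$, natural in $\sigma$,
  \[(V_\sigma,\{f_v\})\longrightarrow(W_\sigma,\{f_v,g_v\})
    \longleftarrow(W_\sigma,\{g_v\}).\]

  \emph{Step 3: adding a cone point.}  Let $G_\sigma$ be the Gram matrix over
  $A$ of the $g_v$ for $v\in\sigma$.  Let $G_\sigma^+$ be obtained from it by
  adding an index $*$, with off-diagonal blocks $-1$ and diagonal block
  $-\epsilon$.  By \eqref{eq:small}, Lemma~\ref{lem:model} applies to
  $\rho(G_\sigma^+)$.  Its conclusion also holds for $\rho(G_\sigma)$, whose
  Schur complements are principal submatrices of those of $\rho(G_\sigma^+)$.
  By (D2), both matrices are invertible over $A$.  Thus
  \[T_\sigma=\ip{G_\sigma}\qquad\text{and}\qquad T_\sigma^+=\ip{G_\sigma^+}\]
  are forms.  Denote the blocks of their standard bases by $g_v$ and $g_*$.
  Each $g_v$ is a frame in both forms.

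  If $g$ is a convex combination of the $g_v$, then $\ip{g,g}<0$ by Step~2.  For
  $0\le t\le1$ the Gram matrix of $(1-t)g+tg_*$ is therefore
  \[(1-t)^2\ip{g,g}-2t(1-t)-t^2\epsilon<0.\]
  By Lemma~\ref{lem:frames}(1), $(T_\sigma,\{g_v\})$ and
  $(T_\sigma^+,\{g_v,g_*\})$ are objects of $\D$.

  For $\sigma'\subseteq\sigma$ the evident maps $T_{\sigma'}\to T_\sigma$ and
  $T^+_{\sigma'}\to T^+_\sigma$ are isometric and take a frame to a frame.  By
  Lemma~\ref{lem:frames}(2) they are morphisms of $\E$.  The same holds for the
  three maps in
  \[(W_\sigma,\{g_v\})\longleftarrow(T_\sigma,\{g_v\})\longrightarrow
    (T_\sigma^+,\{g_v,g_*\})\longleftarrow(\ip{-\epsilon1_q},\{g_*\}).\]
  These are natural in $\sigma$, and the last object does not depend on
  $\sigma$.  Thus $\Phi$ is connected to a constant functor by natural
  transformations, as desired.
\end{proof}

\subsection{The cofiber sequence}

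\begin{theorem}\label{thm:cofiber}
  For every dense pair $A\to B$ there is a cofiber sequence
  \[\KP(A)\longrightarrow\GW(A)\xrightarrow{\ s_-\ }\Kt(B).\]
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:cone} it suffices to show that $\nu$ becomes an equivalence
  after group completion.  By Lemma~\ref{lem:fiber} and
  Proposition~\ref{prop:contractible}, $\nu$ is an equivalence over the
  component of $B^q$ for every $q$.

  The map $\nu$ is also surjective on $\pi_0$.  Indeed, let $e$ be a projection
  in a matrix algebra over $B$, and choose a hermitian matrix $G$ over $A$ close
  to $1-2e$.  The segment from $1-2e$ to $\rho(G)$ defines a form over $B_1$.  By
  (C2) and (C3), the negative part of $\ip{G}_B$ is isomorphic to the image of
  $e$.

  It follows that for every form $V$ there is a form $V'$ such that
  $\nu(V\perp V')$ is free, say of rank $q$.  Then $V\perp V'$ lies in the
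  component of $\ip{-1_q}$.  Thus $\ip{-1}$ is cofinal in $\pi_0|\E|$, just as
  $B$ is cofinal in $\pi_0|\Proj(B_\bullet)|$.  The map of Grothendieck groups is
  surjective.  It is also injective: if $[V]-q[\ip{-1}]$ maps to zero, then
  $\nu(V\perp\ip{-1_r})\cong B^{q+r}$ for some $r$, and so $V\perp\ip{-1_r}$
  lies in the component of $\ip{-1_{q+r}}$.  By the group completion theorem
  \cite{mcduffsegal}, the map on base components of the group completions is a
  homology isomorphism.  These are infinite loop spaces, so it is an
  equivalence.
\end{proof}

\section{Comparison with algebraic $K$-theory}\label{sec:two}

\subsection{Higher Witt groups}

The involution $\iota$ gives a natural splitting
\[\GW(A)[1/2]\simeq\GW^+(A)\oplus\GW^-(A)\]
into eigenspectra.  Let $\phi:\GW(A)\to K(A)$ be the forgetful map and
$h:K(A)\to\GW(A)$ the hyperbolic map.  On homotopy groups they satisfy
\[\phi h=1+\tau,\qquad h\phi=1+\iota,\qquad \tau\phi=\phi=\phi\iota,\qquad
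  \iota h=h=h\tau.\]
Consequently $\phi$ vanishes on $\GW_n^-(A)$ and restricts to an isomorphism
\begin{equation}\label{eq:plus}
  \GW^+_n(A)\xrightarrow{\ \cong\ }K_n(A)[1/2]^\tau,
\end{equation}
and $\GW_n^-(A)$ is the higher Witt group $\operatorname{coker}(h)[1/2]$.

We will use Karoubi's periodicity theorem \cite{karoubi-quillen,karoubi-fund}
(see also \cite{schlichting}).  It states that, for rings in which $2$ is
invertible and for $n\ge0$, the $n$-th Witt group of hermitian forms is naturally
isomorphic to the $(n+2)$-nd Witt group of skew-hermitian forms after inverting
$2$.  Over $A[i]$, multiplication by $i$ identifies these two kinds of forms.  We
obtain isomorphisms, natural in $A$,
\begin{equation}\label{eq:period}
  \GW^-_n(A[i])\cong\GW^-_{n+2}(A[i])\qquad(n\ge0).
\end{equation}

Our goal is to identify $\GW^-(A)$ with $\Kt(B)[1/2]$.  For $C^*$-algebras this
is due to Karoubi, and for commutative rings the statement on $\pi_0$ is closely
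related to a theorem of Brumfiel \cite{brumfiel}.  We follow Karoubi's strategy
of reducing to degrees $0$ and $1$ by periodicity.

\begin{lemma}\label{lem:low}
  Let $A\to B$ be a dense pair satisfying (D3).  Then
  $s_-:\GW^-_n(A)\to\Kt_n(B)[1/2]$ is an isomorphism for $n=0,1$.
\end{lemma}

\begin{proof}
  Let $s=s_+-s_-$.  This vanishes on $\GW_n^+$ and equals $-2s_-$ on $\GW_n^-$.
  It therefore suffices to show that the cokernel of
  $s:\GW_n(A)\to\Kt_n(B)$ is $2$-primary torsion, and that every element of its
  kernel has trivial component in $\GW_n^-(A)$.

  \emph{The case $n=0$.}  We have $s\ip{1}=[B]$.  If $e$ is an $m\times m$
  projection and $G$ is close to $1-2e$, then $s\ip{G}=m[B]-2[e]$.  So the
  cokernel is killed by $2$.

  Modulo hyperbolic forms, an element of the kernel is represented by a form
  $V$, and we are free to replace $V$ by $V\perp V$.  Choose a module $V'$ with
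  $V\oplus V'$ free.  Replacing $V$ by $V\perp V\perp h(V')$, we may assume that
  its underlying module is free of even rank $2m$.  Then $2s_\pm(V)=2m[B]$.
  After doubling again and adding copies of $\ip{1}\perp\ip{-1}$, we may assume
  that $V$ is free of rank $2m$ and that $V_B\cong\ip{1_m}\perp\ip{-1_m}$.
  Approximate the corresponding basis of $V_B$ by a basis of $V$, and make its
  second half orthogonal to its first.  This gives $V\cong\ip{p}\perp\ip{-p'}$
  for $m\times m$ matrices with $\rho(p),\rho(p')>0$.  By (D3), the sum of $2^r$
  copies of $V$ is hyperbolic for large $r$.

  \emph{The case $n=1$.}  By (D1) and (D2), every element of $\Kt_1(B)$ has the
  form $[\rho(g)]$ with $g\in\GL_m(A)$.  Apply (D3) to $g^*g$ to obtain $r$ and
  $f$.  Then $u=g^{\oplus2^r}f^{-1}$ is unitary, and
  $s[u]=[\rho(u)]=2^r[\rho(g)]$.  So the cokernel is $2$-primary torsion.

  Now suppose that $s(x)=0$.  Deforming $\rho(g)$ to a unitary shows that
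  $s_\pm h[g]=[\rho(g)]$.  After subtracting a hyperbolic class we may therefore
  assume that $s_+(x)=s_-(x)=0$.  By Theorem~\ref{thm:cofiber} and
  Lemma~\ref{lem:cofinal}, $x=[u]$ for some $u\in U_m(A)$.  Since $s_+(x)=0$,
  after increasing $m$ we may assume that $\rho(u)$ lies in the identity
  component of $U_m(B)$.

  For a skew-adjoint matrix $y$ over $A$ or $B$, the matrices $1\pm y$ are
  invertible (using (D2) in the first case), and the Cayley transform
  $c(y)=(1+y)(1-y)^{-1}$ is unitary.  Conversely, every unitary $w$ with $1+w$
  invertible is a Cayley transform.  Thus $\rho(u)$ is a product of Cayley
  transforms over $B$.  Approximating each factor over $A$ gives
  $u=c(y_1)\cdots c(y_l)u'$ with $\rho(u')$ close to $1$, and then $u'$ is itself
  a Cayley transform over $A$.  It therefore suffices to show that
  $[w]=\iota[w]$ for $w=c(y)$.

  The difference $[w]-\iota[w]$ is the class of the isometry $\diag(w,w^{-1})$
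  of $\ip{1_m}\perp\ip{-1_m}$.  In the hyperbolic coordinates $(a+b,a-b)$, and
  with $z=2y(1-y^2)^{-1}$, this isometry has matrix
  \[\frac12\begin{pmatrix}w+w^{-1}&w-w^{-1}\\w-w^{-1}&w+w^{-1}\end{pmatrix}
    =\begin{pmatrix}1&y\\0&1\end{pmatrix}
     \begin{pmatrix}1&0\\z&1\end{pmatrix}
     \begin{pmatrix}1&y\\0&1\end{pmatrix}.\]
  Since $y$ and $z$ are skew-adjoint, each factor is an isometry.  Each is also a
  commutator of isometries; for example, the first is the commutator of
  $\diag(2,1/2)$ with
  $\left(\begin{smallmatrix}1&y/3\\0&1\end{smallmatrix}\right)$.  Thus
  $[w]-\iota[w]=0$, as desired.
\end{proof}

\begin{proposition}\label{prop:witt}
  If $A\to B$ is a dense pair with roots, then
  $s_-:\GW^-(A)\to\Kt(B)[1/2]$ is an equivalence.
\end{proposition}

\begin{proof}
  Apply Lemma~\ref{lem:low} to the pairs $A[i]\to B[i]$ and $B_k[i]\to B_k[i]$.
  Since topological $K$-theory is homotopy invariant, the map
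  $\GW_n^-(A[i])\to\GW_n^-(B_k[i])$ is an isomorphism for $n=0,1$.  By
  \eqref{eq:period} it is an isomorphism for all $n\ge0$.

  Taking the real part of a pairing gives a transfer $\GW(A[i])\to\GW(A)$.  This
  is natural in $A$ and commutes with $\iota$, and its composite with extension
  of scalars is $V\mapsto V\perp V$.  Hence $\GW^-(A)\to\GW^-(B_k)$ is a retract
  of an equivalence, and so is an equivalence for every $k$.  Taking
  realizations gives $\GW^-(A)\simeq|\GW^-(B_\bullet)|$.

  By (C4), the map $(s_+,s_-):|\GW(B_\bullet)|\to\Kt(B)\oplus\Kt(B)$ is an
  equivalence, and under it $\iota$ exchanges the two summands.  Thus $s_-$
  restricts to an equivalence $|\GW^-(B_\bullet)|\to\Kt(B)[1/2]$.
\end{proof}

\subsection{The comparison theorem}

\begin{theorem}\label{thm:two}
  Let $A\to B$ be a dense pair with roots.  The forgetful map induces
  isomorphisms
  \[\KP_n(A)[1/2]\cong K_n(A)[1/2]^\tau\qquad(n\ge0).\]
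  The map $H_*(U_\infty(A);\Zh)\to H_*(\GL_\infty(A);\Zh)$ is split injective,
  and
  \[H_*(U_\infty(A);\Q)\cong\Sym\Big(\bigoplus_{n\ge1}K_n(A)_\Q^\tau\Big).\]
\end{theorem}

\begin{proof}
  By Proposition~\ref{prop:witt}, after inverting $2$ the long exact sequence of
  Theorem~\ref{thm:cofiber} identifies $\KP_n(A)$ with a complement to
  $\GW_n^-(A)$ in $\GW_n(A)$.  The first claim now follows from \eqref{eq:plus}.

  It follows that the composite of $\KP(A)[1/2]\to K(A)[1/2]$ with the
  projection onto the $+1$-eigenspectrum of $\tau$ is an equivalence.  Thus, away
  from $2$, the space $\Omega_0^\infty\KP(A)$ is a retract of
  $\Omega_0^\infty K(A)$.  The rational homology of a connected infinite loop
  space is free on its rational homotopy groups, so the remaining claims follow
  from Lemma~\ref{lem:cofinal}.
\end{proof}

\begin{nonexample}
  An embedding $\Q(\sqrt2)\to\R$ is a dense pair, so Theorem~\ref{thm:cofiber}
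  applies to it.  However, the conclusion of Theorem~\ref{thm:two} fails.  If
  $\sqrt2$ has positive image, then $\ip{1}-\ip{\sqrt2}$ lies in the kernel of
  $\KP_0\to K_0$, and the signature at the other real place shows that it has
  infinite order.
\end{nonexample}

\section{Applications}\label{sec:applications}

\subsection{Compact groups and $C^*$-algebras}

By Example~\ref{ex:cstar}, the results above hold for every $C^*$-algebra.

\begin{corollary}\label{cor:cstar}
  Let $A$ be a $C^*$-algebra.  Integrally, $U_\infty(A)$ has the homology of the
  base component of the infinite loop space of the fiber of
  $s_-:\GW(A)\to\Kt(A)$.  Moreover, all of the conclusions of
  Theorem~\ref{thm:two} hold for $A$.
\end{corollary}

Combining this with Sah's stability theorem \cite{sah} gives the following.

\begin{corollary}
  Let $A=\R$, $\C$ or $\mathbb H$ with the usual conjugation, so that $U_n(A)$
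  is $O(n)$, $U(n)$ or $Sp(n)$.  For $d<n$ the map
  \[H_d(U_n(A);\Zh)\longrightarrow H_d(\GL_n(A);\Zh)\]
  is split injective, and $H_d(U_n(A);\Q)$ is the degree $d$ part of
  $\Sym\big(\bigoplus_{m\ge1}K_m(A)^\tau_\Q\big)$.
\end{corollary}

\begin{example}
  For $A=\R$ the involution $\tau$ is the Adams operation $\psi^{-1}$.  The
  stable rational homology of $O(n)$ is therefore free on the even weight part
  of $K_{>0}(\R)_\Q$.  For $A=\C$ it is the composite of $\psi^{-1}$ with complex
  conjugation.  The stable rational homology of $U(n)$ is therefore free on the
  part of $K_{>0}(\C)_\Q$ on which conjugation acts by $(-1)^j$ in weight $j$.
\end{example}

\subsection{Formally real fields}

Let $F$ be a formally real field, with the trivial involution.  Its \emph{real
holomorphy ring} (see \cite{becker}) is
\[\mathcal H=\{a\in F\mid\text{there is an $n\in\Z$ with $-n\le a\le n$ in every
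    ordering of $F$}\}.\]
Each ordering $P$ determines a ring homomorphism
\[\lambda_P:\mathcal H\to\R,\qquad
  \lambda_P(a)=\inf\{r\in\Q\mid a\le_P r\}.\]
The map $P\mapsto\lambda_P$ is continuous on the compact space of orderings.  Its
image is a compact Hausdorff space $X\subseteq\R^{\mathcal H}$.

\begin{lemma}\label{lem:holo}
  The evaluation map $\rho:\mathcal H\to C(X,\R)$ is a dense pair with roots,
  and $O_n(\mathcal H)=O_n(F)$ for all $n$.
\end{lemma}

\begin{proof}
  The image of $\rho$ is a $\Q$-subalgebra that separates points, so (D1) follows
  from the Stone--Weierstrass theorem.  If $\rho(a)$ vanishes nowhere, then by
  compactness there is an $n$ with $|a|>1/n$ in every ordering, and so
  $a^{-1}\in\mathcal H$.  Taking determinants gives (D2).  The entries of an
  orthogonal matrix over $F$ lie between $-1$ and $1$ in every ordering, which
  proves the last claim.

  It remains to check (D3).  Let $p$ be a hermitian matrix over $\mathcal H$ or
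  $\mathcal H[i]$ with $\rho(p)>0$.  Its leading principal minors lie in
  $\mathcal H$ and are positive on $X$, so they are units.  Thus $p=L^*DL$, where
  $L$ is unipotent upper triangular and $D$ is diagonal with entries in
  $\mathcal H$ that are positive on $X$.  Since $[\rho(L)]=0$, it suffices to
  treat a single such entry $a$.

  The element $a$ is positive in every ordering, so by Artin's theorem it is a
  sum of $2^r$ squares for some $r$.  By Pfister's theorem there is a matrix
  $f\in\GL_{2^r}(F)$ with $f^tf=ff^t=a\cdot1$; see \cite{lam} for both results.
  Each entry $x$ of $f$ satisfies $x^2\le a$ in every ordering, so $f$ and
  $f^{-1}=a^{-1}f^t$ are defined over $\mathcal H$.  The matrix $f'=f\oplus f^t$
  satisfies $(f')^tf'=a\cdot1$.  Its class in $\Kt_1$ is that of
  $\rho(ff^t)=\rho(a)\cdot1$, which is zero because $\rho(a)>0$.
\end{proof}

Theorems~\ref{thm:cofiber} and~\ref{thm:two} now give the following.

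\begin{theorem}\label{thm:field}
  Let $F$ be a formally real field.  Integrally, $O_\infty(F)$ has the homology
  of $\Omega_0^\infty\KP(\mathcal H)$, and there is a cofiber sequence
  \[\KP(\mathcal H)\longrightarrow\GW(\mathcal H)\longrightarrow\Kt(C(X,\R)).\]
  Moreover $\KP_n(\mathcal H)[1/2]\cong K_n(\mathcal H)[1/2]^\tau$, the map
  $O_\infty(F)\to\GL_\infty(\mathcal H)$ is split injective on homology with
  $\Zh$ coefficients, and
  \[H_*(O_\infty(F);\Q)\cong
    \Sym\Big(\bigoplus_{n\ge1}K_n(\mathcal H)^\tau_\Q\Big).\]
\end{theorem}

If $F$ has finite Pythagoras number then, by \cite{vogtmann}, this describes
$H_d(O_n(F))$ for all $n$ that are large relative to $d$.

\begin{example}
  If $F$ is a number field with a real place, then $\mathcal H=F$ and $X$ is the
  set of real places.  The stable rational homology is an exterior algebra with
  one generator in each degree $3,7,11,\ldots$ for each complex place, in
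  agreement with \cite{borelyang}.  If $F$ is real closed then $X$ is a point,
  and $\mathcal H$ is the valuation ring of elements bounded by an integer.
\end{example}

\subsection{Failure of rational stability}

Recall that the \emph{level} of a field is the least $s$ such that $-1$ is a sum
of $s$ squares.

\begin{proposition}\label{prop:level}
  Let $F$ be a formally real field with a discrete valuation $v$ whose residue
  field $\kappa$ has characteristic $0$ and finite level $s$.  For $n\le s$ the
  map $H_2(O_n(F);\Q)\to H_2(O_\infty(F);\Q)$ is not surjective.
\end{proposition}

\begin{proof}
  For a ring $R$, the indecomposables of $H_*(\GL_\infty(R);\Q)$ in degree $2$
  are naturally $K_2(R)_\Q$.  Composing with the tame symbol gives a map
  \[\partial:H_2(O_\infty(F);\Q)\longrightarrow K_2(F)_\Q\longrightarrow
    \kappa^\times\otimes\Q.\]
  If $n\le s$ then the sum of $n$ squares is anisotropic over $\kappa$, so every
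  unit vector in $F^n$ has coordinates in the valuation ring $\mathcal O_v$.
  Thus $O_n(F)\subseteq\GL_n(\mathcal O_v)$.  Since the tame symbol vanishes on
  $K_2(\mathcal O_v)$, the map $\partial$ vanishes on the image of
  $H_2(O_n(F);\Q)$.

  It remains to show that $\partial\ne0$.  Choose
  $y_1,\ldots,y_s\in\mathcal O_v$ such that $b=1+\sum y_j^2$ has $v(b)>0$, and
  let $a=b/(1+b)$.  Then $v(a)>0$, and $1/2\le a\le1$ in every ordering, so $a$
  is a unit of $\mathcal H$.  The symbol $\{a,2\}\in K_2(\mathcal H)$ is fixed by
  $\tau$, which inverts both of its entries.  By Theorem~\ref{thm:field} it comes
  from $\KP_2(\mathcal H)_\Q$, and hence from $H_2(O_\infty(F);\Q)$.  Its tame
  symbol is $2^{\pm v(a)}$, which has infinite order in $\kappa^\times$.
\end{proof}

\begin{corollary}\label{cor:unstable}
  Let $F=\R(x_1,x_2,\ldots)$.  For infinitely many $n$ the map
  $H_2(O_n(F);\Q)\to H_2(O_{n+1}(F);\Q)$ is not surjective.
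\end{corollary}

\begin{proof}
  Let $m$ be a power of $2$.  By Pfister's theorem on levels \cite{lam}, the
  valuation defined by the irreducible polynomial $1+x_1^2+\cdots+x_m^2$ has
  residue field of level $m$.  As $m$ is arbitrarily large,
  Proposition~\ref{prop:level} shows that no $H_2(O_n(F);\Q)$ surjects onto the
  colimit $H_2(O_\infty(F);\Q)$.
\end{proof}

The obstruction used here depends only on the levels of the residue fields of
$F$.  We do not know whether there are others.

\begin{question}
  Suppose that the levels of the nonreal residue fields of all valuations on $F$
  are bounded.  Are the groups $O_n(F)$ homologically stable with $\Zh$
  coefficients?
\end{question}

\end{document}
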